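\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbf H}
\newcommand{\UU}{\mathbf U}
\newcommand{\VV}{\mathbf V}
\newcommand{\ff}{\mathbf f}
\newcommand{\DD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\ow}{\overline w}
\newcommand{\uw}{\underline w}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Optimal Blow-Up Rate of the $L_\beta$-Gradient Flow\\ in a K\"ahler Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
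\maketitle

\begin{abstract}
We show that at a finite singular time $T$ of the $L_\beta$-gradient flow of closed symplectic surfaces, the squared norm of the second fundamental form exceeds the Type~I rate by a factor of order $\log\log\frac1{T-t}$ along a sequence of times. This factor is optimal for every $\beta$. We construct a genus two surface in a flat torus, with arbitrarily small K\"ahler angle, that becomes singular at exactly this rate. The singularity is modeled on translating solitons.
\end{abstract}

\section{Introduction}

Let $(M,\omega,J)$ be a compact K\"ahler surface with metric $\bar g$. An immersion $F:\Sigma\to M$ of a closed oriented surface has a K\"ahler angle $\alpha$, given by $F^*\omega=\cos\alpha\,d\mu$, and is symplectic when $\cos\alpha>0$. We write $h$ for its second fundamental form and $\HH$ for its mean curvature vector. For $\beta\ge0$, Han, Li, and Sun \cite{HLS1,HLS} introduced the functional $L_\beta=\int_\Sigma\cos^{-\beta}\alpha\,d\mu$ and its gradient flow
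\begin{equation}\label{flow}
\frac{\partial F}{\partial t}
=\frac{\cos^3\alpha\,\HH-\beta\bigl(J(J\nabla\cos\alpha)^\top\bigr)^\perp}
{\cos\alpha\,(\cos^2\alpha+\beta\sin^2\alpha)}.
\end{equation}
The case $\beta=0$ is symplectic mean curvature flow.

A singularity at time $T<\infty$ is of Type~I if $(T-t)\max|h|^2$ stays bounded. Chen and Li \cite{CL} and M.-T.~Wang \cite{MW} excluded such singularities when $\beta=0$ and $M$ is K\"ahler--Einstein. W.~Wang \cite{WW} recently excluded them for $\beta>0$ in every compact K\"ahler surface. These arguments give no rate of growth for $(T-t)\max|h|^2$. We determine the optimal rate.

\begin{theorem}\label{main}
Suppose that $\beta>0$, or that $\beta=0$ and $M$ is K\"ahler--Einstein. Let $F:\Sigma\times[0,T)\to M$ be a maximal smooth solution of \eqref{flow} with symplectic initial surface and $T<\infty$. Then
\begin{equation}\label{rate-h}
\limsup_{t\uparrow T}\frac{(T-t)\max_{\Sigma_t}|h|^2}{\log\log\frac1{T-t}}\ge\frac12.
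\end{equation}
More precisely, if
\begin{equation}\label{slow}
(T-t)\max_{\Sigma_t}|h|^2=O\bigl(|\log(T-t)|^\eps\bigr)\qquad\text{for every }\eps>0,
\end{equation}
then
\begin{equation}\label{rate-f}
\limsup_{t\uparrow T}\frac{(T-t)\max_{\Sigma_t}|\partial_tF|^2}{\log\log\frac1{T-t}}\ge1.
\end{equation}
\end{theorem}

Neither the rate in \eqref{rate-h} nor the constant in \eqref{rate-f} can be improved, for any $\beta$.

\begin{theorem}\label{sharp}
For every $\delta>0$ there are a flat K\"ahler torus $M$, a closed surface $\Sigma$ of genus two, and a smooth family of symplectic immersions $F:\Sigma\times[0,T)\to M$, with $T<\infty$ and $\alpha\le\delta$, that solves \eqref{flow} for all $\beta\ge0$ and satisfies
\[
\lim_{t\uparrow T}\frac{(T-t)\max_{\Sigma_t}|\partial_tF|^2}{\log\log\frac1{T-t}}=1,
\qquad
\limsup_{t\uparrow T}\frac{(T-t)\max_{\Sigma_t}|h|^2}{\log\log\frac1{T-t}}<\infty.
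\]
For any $t_k\uparrow T$, the surfaces $\Sigma_{t_k}$, rescaled by $\max|h|$ about points of maximal curvature, subconverge to a complete nonflat translating soliton.
\end{theorem}

The $\log\log$ rate was found by Angenent and Vel\'azquez \cite{AV} for cusps of immersed plane curves. Our example is an almost calibrated Lagrangian mean curvature flow for a second complex structure on $M$. For such flows, Sz\'ekelyhidi \cite{Sz} constructed neck pinches in a compact surface, Lotay and Oliveira \cite{LO} bounded their mean curvature from below, and Stolarski and Su \cite{SS} constructed singularities with power rates in dimensions at least three.

The mechanism here is different: a teardrop-shaped holomorphic disc shrinks to a point, as proposed by Joyce \cite[Conjecture 3.33]{J}. The existence of teardrop singularities is left open in \cite{Sz}. Joyce, Lee, and Tsui \cite[Question 3.4]{JLT} and Neves and Tian \cite{NT} asked whether the translating solitons of \cite{JLT}, whose angle has small oscillation, arise as blow-up limits; see also \cite{HLS2}. Theorem~\ref{sharp} shows that translating solitons with arbitrarily small oscillation do arise. We do not identify them with the explicit solitons of \cite{JLT}, and we do not determine the best constant in \eqref{rate-h}.

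Section~\ref{s2} contains the evolution equations, and Section~\ref{s3} proves Theorem~\ref{main}. We construct the example in Section~\ref{s4} and compute its blow-up rate in Section~\ref{s5}. Appendix~\ref{app} states the standard parabolic estimates that we use.

\section{Evolution equations and the monotonicity formula}\label{s2}

In this section and the next, $F$ is as in Theorem~\ref{main}. Constants $c,C>0$ may depend on the solution, but not on points, times, or scales. Throughout the paper we write
\[
v=\cos\alpha,\qquad \ff=\partial_tF,\qquad s=T-t,\qquad \tau=\log(1/s).
\]

\begin{theorem}[{\cite[Corollary 2.4 and Theorem 3.1]{HLS}; \cite{CL,MW} for $\beta=0$}]\label{known}
On $\Sigma\times[0,T)$, the function $v$ has a positive lower bound and $|h|$ is unbounded.
\end{theorem}

We use the frames of \cite{HLS,WW}. Where $v<1$, choose an oriented orthonormal tangent frame $e_1,e_2$ and an orthonormal normal frame $\nu_3,\nu_4$ with $Je_1=ve_2+\sin\alpha\,\nu_3$ and $Je_2=-ve_1-\sin\alpha\,\nu_4$. Set
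\[
\VV=e_2(\alpha)\nu_3+e_1(\alpha)\nu_4,\qquad \UU=\HH+\VV,\qquad
\lambda=\frac{v^2}{v^2+\beta\sin^2\alpha}.
\]
Then $\ff=\lambda\UU-\VV$ is a convex combination of $\HH$ and $-\VV$, and $e_i(\alpha)=-h^4_{i1}-h^3_{i2}$. Together with the variation formula for $h$ \cite[Proposition 2.3]{WW}, this gives
\begin{equation}\label{basic}
|\ff|^2\le2|h|^2,\qquad |\nabla_{\partial_t}h|\le|\nabla^2\ff|+C|\ff|\bigl(|h|^2+|\bar R|\bigr),
\end{equation}
where $\bar R$ is the curvature of $M$.

For a normal vector $\xi$, let $\iota_\xi$ denote contraction with $\xi$ followed by pullback to $\Sigma$. We have $\iota_\xi\omega=\sin\alpha\,(-\xi^3e^1+\xi^4e^2)$. Hence
\begin{equation}\label{forms}
\begin{gathered}
\iota_\VV\omega=-{*dv},\qquad d\alpha\wedge\iota_\xi\omega=\sin\alpha\,\langle\xi,\VV\rangle\,d\mu,\\
\partial_t(v\,d\mu)=\bigl(\partial_tv-v\langle\ff,\HH\rangle\bigr)d\mu=d\iota_\ff\omega.
\end{gathered}
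\end{equation}
The last line is Cartan's formula and holds for any normal variation.

\begin{lemma}
Along the flow,
\begin{gather}
\partial_t(v^{-\beta}d\mu)=-(1+\beta)\lambda^{-1}v^{-\beta}|\ff|^2d\mu-d\bigl(\beta v^{-\beta-1}\iota_\ff\omega\bigr),\label{energy}\\
(\partial_t-\Delta)v\ge c\bigl(|\HH|^2+|\ff|^2\bigr)-C|\nabla v|^2-C.\label{angle}
\end{gather}
\end{lemma}

\begin{proof}
Both statements are trivial in the interior of the set of complex points of a time slice, so by continuity we may assume $v<1$. By \eqref{forms},
\begin{align*}
\partial_t(v^{-\beta}d\mu)&=-(1+\beta)v^{-\beta}\langle\ff,\HH\rangle d\mu-\beta v^{-\beta-1}d\iota_\ff\omega\\
&=-(1+\beta)v^{-\beta-2}\langle\ff,v^2\HH-\beta\sin^2\alpha\,\VV\rangle d\mu-d\bigl(\beta v^{-\beta-1}\iota_\ff\omega\bigr),
\end{align*}
which is \eqref{energy}.

For the normal variation $\HH$ one has $(\partial_t-\Delta)v=v(|\UU|^2+|\VV|^2)+O(|\bar R|)$ \cite{CL,MW}. Comparison with \eqref{forms} gives the pointwise identity ${*d}\iota_\UU\omega=2v\langle\UU,\VV\rangle+O(1)$. For the variation $\ff$ we therefore get
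\[
(\partial_t-\Delta)v=v\bigl(\lambda|\UU|^2+|\VV|^2\bigr)+\Bigl(v(\lambda-1)+\frac{d\lambda}{d\alpha}\sin\alpha\Bigr)\langle\UU,\VV\rangle+O(1).
\]
The middle term is $O(|\UU||\nabla v|)$, because $|\nabla v|=\sin\alpha\,|\VV|$. Since $v,\lambda\ge c$, \eqref{angle} follows.
\end{proof}

We need two consequences of the weighted monotonicity formula of \cite{HLS}, and include the derivation. Fix $r_0$ less than half the injectivity radius of $M$. Given a center $X\in M$, let $y$ denote the radial vector field, so that $|y|$ is the distance to $X$.

\begin{proposition}\label{mono}
The area of $F_t^{-1}(B_r(X))$ is at most $Cr^2$ for all $X,r,t$. Moreover, with $\rho=(4\pi s)^{-1}e^{-|y|^2/4s}$,
\begin{equation}\label{diss}
\int_0^T\!\!\int_{\{|y|<r_0\}}\Bigl(|\HH|^2+\frac{|y^\perp|^2}{s^2}\Bigr)\rho\,d\mu\,dt<\infty.
\end{equation}
\end{proposition}

\begin{proof}
The total area is bounded, by \eqref{energy}. For large $j$, \eqref{angle} gives
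\[
(\partial_t-\Delta)v^{-j}\le jv^{-j}\bigl(C-c(|\HH|^2+|\ff|^2)\bigr).
\]
Along the flow we also have
\[
(\partial_t+\Delta)\rho=\Bigl(-\frac{|y^\perp|^2}{4s^2}-\frac{\langle\ff+\HH,y^\perp\rangle}{2s}+O\Bigl(\frac{|y|^2}s\Bigr)\Bigr)\rho,
\qquad \frac{|y|^2}s\rho\le s^{-1/2}\rho+C.
\]
Let $\chi$ be a cutoff supported in $B_{2r_0}(X)$ and equal to one on $B_{r_0}(X)$, and set $\Psi=\int v^{-j}\chi^2\rho\,d\mu$. If $j$ is fixed large enough, all terms containing $\ff$ or $\HH$ are absorbed, and
\[
\Psi'\le-\frac18\int\Bigl(|\HH|^2+\frac{|y^\perp|^2}{s^2}\Bigr)\chi^2\rho\,d\mu+Cs^{-1/2}\Psi+C.
\]
Integration bounds $\Psi$ and proves \eqref{diss}. For $t_1\ge T/2$ and $r\le r_0$, the same computation with $s=t_1+r^2-t$ gives the area bound at time $t_1$. The other cases of the area bound are immediate.
\end{proof}

\section{A lower bound for the blow-up rate}\label{s3}

Under \eqref{slow}, we show from \eqref{diss} that the surface is at certain times almost flat in a ball of radius nearly $2\sqrt{s\log\tau}$. If \eqref{rate-f} fails, no point outside this ball reaches the center by time $T$. The following lemma then propagates the flatness. An estimate \emph{in} a ball of $M$ is meant at all points of $\Sigma$ mapped into it.

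\begin{lemma}\label{prop}
There are $c,C>0$ with the following property. Let $0<b\le1$, $D\ge0$, $R\ge D+4$, $0<r\le\eps\le c/R$, and $2r^2\le t_1<T$. Set $t_0=t_1-r^2$ and $Y=F(\bar x,t_1)$, where $\bar x\in\Sigma$. Assume that
\begin{enumerate}
\item[(i)] $d_{\bar g}(F(x,t),F(x,t_0))\le Dr$ for all $x\in\Sigma$ and $t\in[t_0,t_1]$;
\item[(ii)] $r|h|\le\eps$ in $B_{Rr}(Y)$ at time $t_0$;
\item[(iii)] $r|h|\le1/b$ in $B_{br}(Y)$ for $t\in[t_1-2r^2,t_1]$.
\end{enumerate}
Then $r|h|(\bar x,t_1)\le Cb^{-4}E^{1/2}$, where $E=R\eps+e^{-c(R-D)^2}$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and center $y$ at $Y$.

\smallskip\noindent\emph{Step 1. A relative energy.}
On $U=F_{t_0}^{-1}(B_R(Y))$ we have $\nabla^2|y|^2\ge g$ at time $t_0$, by (ii). The negative gradient lines of $|y|^2$ thus have length at most $2R$ and end at nondegenerate minima. The basins of these minima are open, so each component of $U$ is a single basin.

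Fix a component, and let $v_0$ be the value of $v$ at its minimum point. Choose an orthogonal almost complex structure on $B_R(Y)$, constant in a radially parallel frame, for which the oriented tangent plane at that point is complex. Its fundamental form $\omega_0$ satisfies $|\bar\nabla\omega_0|\le C\eps$, since the original scale was at most $\eps$. Put $\hat v={*F^*\omega_0}$ and
\begin{align*}
W&=v^{-\beta}+\beta v_0^{-\beta-1}v-(1+\beta)v_0^{-\beta}\hat v\\
&=\bigl[v^{-\beta}-v_0^{-\beta}+\beta v_0^{-\beta-1}(v-v_0)\bigr]+(1+\beta)v_0^{-\beta}(1-\hat v).
\end{align*}
Doing this on each component defines $W$ on $U\times[t_0,t_1]$. It is comparable to $\beta(v-v_0)^2+1-\hat v$. Integrating (ii) along the gradient lines gives $W\le CR^2\eps^2$ at time $t_0$. By \eqref{energy} and Cartan's formula,
\begin{gather*}
\partial_t(W\,d\mu)\le\bigl(-|\ff|^2+C\eps|\ff|\bigr)d\mu-d\sigma,\\
\sigma=\beta(v^{-\beta-1}-v_0^{-\beta-1})\iota_\ff\omega+(1+\beta)v_0^{-\beta}\iota_\ff\omega_0.
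\end{gather*}
Since $|\iota_\ff\omega_0|^2=(1-\hat v^2)|\ff|^2$, we have $|\sigma|\le C|\ff|\sqrt W$.

\smallskip\noindent\emph{Step 2. An integral bound for the speed.}
Let $L=R-D$. Choose $0\le\chi\le1$ with $\chi=1$ on $[0,L/2]$, $\chi=0$ on $[3L/4,\infty)$, and $|\chi'|\le2$. Set
\[
\eta(y,t)=\chi(|y|)\exp\Bigl(-\frac{\gamma|y|^2}{1+t_1-t}\Bigr).
\]
By (i), $\eta\circ F_t$ has compact support in $U$ for $t\in[t_0,t_1]$. Integration by parts gives
\[
\frac d{dt}\int\eta^2W\,d\mu+\frac12\int\eta^2|\ff|^2d\mu
\le\int\bigl(2\eta\,\partial_t\eta+C|\bar\nabla\eta|^2\bigr)W\,d\mu+C\eps^2\int\eta^2d\mu.
\]
For a small fixed $\gamma>0$, the bracket is at most $C\chi'^2e^{-\gamma|y|^2}$. The area bound of Proposition~\ref{mono} now yields
\begin{equation}\label{L2}
\int_{t_0}^{t_1}\!\!\int_{\{|y|\le1\}}|\ff|^2d\mu\,dt\le CE^2.
\end{equation}

\smallskip\noindent\emph{Step 3. The pointwise bound.}
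By (iii) and Lemma~\ref{interior}, each point with $|y|\le b/2$ and $t\in[t_0,t_1]$ lies in a graphical cylinder of size comparable to $b$ inside the domain of \eqref{L2}. On it all derivatives satisfy scale-invariant bounds. The interpolation inequality \eqref{interp} gives
\[
b|\ff|+b^3|\nabla^2\ff|\le C(E/b)^{1/2}
\]
at these points. We may assume that $b^{-5/2}E^{1/2}$ is small, since otherwise (iii) implies the conclusion. Then $F(\bar x,t)\in B_{b/2}(Y)$ for all $t\in[t_0,t_1]$. Integrating \eqref{basic} at $\bar x$ gives $|h|(\bar x,t_1)\le\eps+Cb^{-7/2}E^{1/2}$, which suffices.
\end{proof}

The next lemma quantifies the observation, used in \cite{WW}, that $\HH=y^\perp=0$ forces $h=0$.

\begin{lemma}\label{flat}
Assume \eqref{slow}, and fix $X\in M$ and $0<\vartheta_1<1$. There are $\sigma>0$ and $\tau_k\to\infty$ such that, with $s_k=e^{-\tau_k}$,
\[
\sqrt{s_k}\,|h|\le\tau_k^{-\sigma}\qquad\text{whenever }s_k\le s\le3s_k\text{ and }|y|^2\le4\vartheta_1s\log\tau_k.
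\]
\end{lemma}

\begin{proof}
Since $\sum1/n=\infty$, there are integers $\tau_k\to\infty$ for which the times with $|\tau-\tau_k|\le2$ contribute at most $1/\tau_k$ to \eqref{diss}. Rescale lengths by $s_k^{-1/2}$, and fix $\vartheta_2\in(\vartheta_1,1)$. At these times $\rho\ge c\tau_k^{-\vartheta_2}$ where $|y|^2\le4\vartheta_2s\log\tau_k$. Over this region,
\[
\iint\bigl(|\HH|^2+|y^\perp|^2\bigr)d\mu\,dt\le C\tau_k^{\vartheta_2-1}.
\]
By \eqref{slow}, Lemma~\ref{interior} applies at a scale $\tau_k^{-o(1)}$. With $\sigma=(1-\vartheta_2)/20$, inequality \eqref{interp} gives
\[
|\HH|+|y^\perp|+|\nabla^\perp y^\perp|\le\tau_k^{-4\sigma}
\]
in the region of the statement, for large $k$.

For a unit tangent vector $Z$, the normal part of $\bar\nabla_Zy$ is $h(Z,y^\top)+\nabla_Z^\perp y^\perp=O(s_k|y|^2)$. On a surface, $|h|\le C(|\HH|+|h(\cdot,e)|)$ for any unit tangent vector $e$. Hence $|h|\le C\tau_k^{-2\sigma}$ where $|y|\ge\tau_k^{-2\sigma}$. From any remaining point, a geodesic of length $3\tau_k^{-2\sigma}$ reaches this set. As $|\nabla h|\le\tau_k^{o(1)}$, the lemma follows.
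\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If \eqref{rate-h} fails, then \eqref{slow} holds and, by \eqref{basic}, \eqref{rate-f} fails. It therefore suffices to derive a contradiction from \eqref{slow} and a bound $s|\ff|^2\le\vartheta\log\tau$ near $T$, with $0<\vartheta<1$. Integrating this bound gives
\begin{equation}\label{move}
d_{\bar g}(F(x,t'),F(x,t))\le(2+o(1))\sqrt{\vartheta s\log\tau}\qquad(t\le t'<T,\ t\uparrow T).
\end{equation}
Fix $X\in M$ and $\vartheta_1\in(\vartheta,1)$, and apply Lemma~\ref{flat}. Translate time and rescale so that $T$ becomes $0$ and $T-s_k$ becomes $-1$. Set
\[
d=1+|t|^{1/4}-|y|.
\]
We claim that, for large $k$, $d|h|<1$ on $\Sigma\times[-3,0)$.

This holds for $t\le-1$ by Lemma~\ref{flat}. Suppose that, for infinitely many $k$, equality is first reached at $(\bar x,t_1)$. Put $Y=F(\bar x,t_1)$ and $d_1=d(\bar x,t_1)\le2$. Then $|h|\le2/d_1$ in $B_{d_1/2}(Y)$ for $-3\le t\le t_1$. This supplies hypothesis (iii) in two applications of Lemma~\ref{prop}.

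First take $r=1$ in the rescaled units, $t_0=t_1-1$, $b=d_1/2$, $\eps=\tau_k^{-\sigma}$, and
\[
R=2\sqrt{\vartheta_1|t_0|\log\tau_k}-2,\qquad D=(2+o(1))\sqrt{\vartheta|t_0|\log\tau_k}.
\]
The original scale $\sqrt{s_k}$ is less than $\eps$, and $(R-D)^2\ge c\log\tau_k$. We obtain $d_1^{-1}\le Cd_1^{-4}\tau_k^{-c}$, and hence, with a smaller $c$,
\begin{equation}\label{small}
d_1\le\tau_k^{-c}.
\end{equation}

Next, \eqref{slow} gives $|t_1|d_1^{-2}\le(\tau_k+\log|t_1|^{-1})^{o(1)}$. In view of \eqref{small}, this forces $|t_1|\le d_1^{19/10}$. Now take $r=d_1$, $t_0=t_1-d_1^2$, and $b=1/2$. By \eqref{move} and \eqref{small}, hypothesis (i) holds with $D=d_1^{-1/10}$. Moreover,
\[
|t_0|^{1/4}-|t_1|^{1/4}\ge\tfrac14d_1^2|t_0|^{-3/4}\ge2d_1^{3/4}.
\]
So at time $t_0$ we have $d\ge d_1^{3/4}$, and thus $|h|\le d_1^{-3/4}$, within distance $d_1^{3/4}$ of $Y$. Hypothesis (ii) holds with $\eps=d_1^{1/4}$ and $R=d_1^{-1/8}$. Then $E\to0$, while Lemma~\ref{prop} gives $1\le CE^{1/2}$. This proves the claim.

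Thus $|h|$ is bounded up to time $T$ in a neighborhood of each $X\in M$. Since $M$ is compact, this contradicts Theorem~\ref{known}.
\end{proof}

\section{A symmetric flow with a finite-time singularity}\label{s4}

Let $z_j=x_j+iy_j$ be coordinates on $\C^2$, let $I$ be the standard complex structure, and let $\Omega=dz_1\wedge dz_2$. The form $\omega=\re\Omega$ is the K\"ahler form of an orthogonal complex structure $J$, with holomorphic coordinates $x_1+ix_2$ and $y_1-iy_2$.

On an oriented $I$-Lagrangian surface, $\Omega=e^{i\theta}d\mu$ and $\HH=I\nabla\theta$, so $v=\cos\theta$. If $j$ is the rotation of the tangent plane by $\pi/2$, then $JZ=\cos\theta\,jZ-\sin\theta\,IjZ$ for tangent $Z$. Therefore
\[
\bigl(J(J\nabla v)^\top\bigr)^\perp=\cos\theta\sin\theta\,I\nabla v=-\cos\theta\sin^2\theta\,\HH.
\]
It follows that a Lagrangian mean curvature flow with $|\theta|<\pi/2$ solves \eqref{flow} for every $\beta$, with $\alpha=|\theta|$.

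Mean curvature flow preserves the Lagrangian condition, and $\theta$ solves the heat equation \cite{Sm}, as do the coordinate functions. Following \cite{MW}, we also use the signs of other parallel forms. Set
\[
n_1={*F^*}(dx_1\wedge dy_1-dx_2\wedge dy_2),\qquad
n_2={*F^*}(dy_1\wedge dx_2-dx_1\wedge dy_2).
\]
Each $n_i$ is the cosine of the K\"ahler angle for a constant orthogonal complex structure. Hence $(\partial_t-\Delta)n_i$ is a smooth multiple of $n_i$. Expanding the products gives
\begin{equation}\label{jac}
\begin{aligned}
d(x_1+y_2)\wedge d(x_2+y_1)&=(\cos\theta+n_1)\,d\mu,\\
d(x_1+y_1)\wedge d(x_2-y_2)&=(\cos\theta+n_2)\,d\mu.
\end{aligned}
\end{equation}

\subsection*{The initial surface}

Fix $0<a\le\min\{1,\delta\}/2$ and $\eps=10^{-6}$, and let $N$ be large. Consider $\DD=[0,1]\times[0,2N]$, with coordinate $\zeta=\xi_1+i\xi_2$, and mark the points $O=0$ and $P=iN$. We regard $\DD$ as a pentagon with sides
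\[
S_1=[O,P],\quad S_2=[P,2iN],\quad S_3=\{\xi_2=2N\},\quad S_4=\{\xi_1=1\},\quad S_5=\{\xi_2=0\}.
\]
Let $\Phi=\eta_1-i\eta_2$ be the conformal map of $\DD$ onto a rectangle $\{0\le\eta_1\le1,\ 0\le\eta_2\le b\}$ with
\[
\eta_1=0\text{ on }S_1,\qquad \eta_2=0\text{ on }S_2\cup S_3,\qquad \eta_1=1\text{ on }S_4,\qquad \eta_2=b\text{ on }S_5.
\]
Write $\Phi'=A-iB$, so that $A=\partial_1\eta_1=-\partial_2\eta_2$ and $B=\partial_2\eta_1=\partial_1\eta_2$. The bounded harmonic function $\arg\Phi'$ equals $-\pi/2$ on $S_2$ and $0$ on the other sides. Thus $A,B\ge0$. The maximum principle also gives $\eta_1\ge\xi_1$.

The number $b$ is the least Dirichlet integral of a function equal to $0$ on $S_1$ and $1$ on $S_4$. Horizontal slicing and the competitor $\min\{1,\xi_1+(\xi_2-N)_+\}$ show that $N\le b\le N+1$. After even reflection in $S_5$, the harmonic function $\eta_1-\xi_1$ is bounded by one and vanishes on both vertical sides for $|\xi_2|\le N$. Its gradient is therefore $O(e^{-\pi(N-\xi_2)})$ for $0\le\xi_2\le N-1$. Set $\xi_*=b/(1+\eps)$. For large $N$,
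\begin{equation}\label{A}
|A-1|\le\eps/2\qquad\text{where }\xi_2\le\xi_*+1<N.
\end{equation}
Let $k(\xi_2)$ be smooth, convex, and equal to $(b-(1+\eps)\xi_2)_+$ outside $[\xi_*-1,\xi_*+1]$. Put $e=-k'\in[0,1+\eps]$, and define on $\DD$
\[
F_0=\bigl(\xi_1+ia\eta_1,\ \xi_2+ia(\eta_2-k(\xi_2))\bigr).
\]
This map is $I$-Lagrangian. The forms $F_0^*\Omega$, $n_1d\mu$, and $n_2d\mu$ are $d\xi_1\wedge d\xi_2$ times, respectively,
\begin{equation}\label{pull}
1+a^2(A^2+B^2-Ae)+iae,\qquad 2aB,\qquad a(2A-e).
\end{equation}

Let $M=\C/(2\Z+2ia\Z)\times\C/(4N\Z+i\Z)$, with the complex structure $J$. The involutions
\[
\gamma_1=\gamma_4:z\mapsto(-z_1,z_2),\qquad \gamma_2:z\mapsto(-\bar z_1,\bar z_2),\qquad \gamma_3=\gamma_5:z\mapsto(z_1,-z_2)
\]
generate a group $\Gamma$ of eight isometries of $M$. Each $\gamma_i$ reverses $\omega$ and fixes $F_0(S_i)$ pointwise. Form $\Sigma$ from $\Gamma\times\DD$ by identifying $(\gamma,x)$ with $(\gamma\gamma_i,x)$ for $x\in S_i$. This is a closed connected oriented surface with $8$ faces, $20$ edges, and $10$ vertices, so its genus is two.

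By Schwarz reflection, $F_0$ extends to a smooth equivariant immersion of $\Sigma$. Indeed, $k$ is affine near $S_5$ and zero near $S_2\cup S_3$. The function $\Phi$ is a local coordinate at $P$, and $\zeta$ is one at every other point of $\DD$.

Let $F:\Sigma\times[0,T)\to M$ be the maximal mean curvature flow starting from $F_0$. It is equivariant by uniqueness, and we lift its restriction to $\DD$ to $\C^2$.

\subsection*{Preserved inequalities}

Each function in the following table is odd, up to an additive constant, across the sides listed, and even across the other sides.
\[
\begin{array}{c|c|c|c|c|c}
x_1&y_1&x_2&y_2&\theta,\ n_2&n_1\\\hline
S_1,S_2,S_4&S_1,S_4&S_3,S_5&S_2,S_3,S_5&S_2&S_1,S_3,S_4,S_5
\end{array}
\]
On the listed sides the functions vanish, except that $z_1=1+ia$ on $S_4$ and $x_2=2N$ on $S_3$. When we apply the maximum principle on $\DD$, no boundary check is needed on a side across which the function is even. We obtain, on $\DD\times[0,T)$,
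\begin{equation}\label{signs}
\begin{gathered}
0\le ax_1\le y_1\le a,\qquad 0\le y_2\le\min\{2\eps ax_2,\ C(2N-x_2)\},\\
0\le\theta\le2a\le1,\qquad n_1,n_2\ge0.
\end{gathered}
\end{equation}
To check these at $t=0$, use \eqref{A} and \eqref{pull}. In particular, $\partial_2y_2=a(e-A)$ is at most $2\eps a$ everywhere. It is at least $\eps a/2$ for $\xi_2\le\xi_*-1$ and at least $-2a$ on $[\xi_*-1,\xi_*+1]$, and beyond this interval $y_2=a\eta_2\ge0$. For later times, first bound the individual coordinates. These bounds supply the boundary inequalities for the linear combinations in \eqref{signs}.

For $t>0$, the strong maximum principle shows that $x_1,y_1,y_2$ are positive off the sides on which they vanish by symmetry. By Hopf's lemma, $x_1$ has positive inner normal derivative on $S_2\setminus\{P\}$, and $y_2$ has positive inner normal derivative on $S_5\cup(S_2\setminus S_3)$. From now on $t>0$. Define
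\[
p=x_1+y_1,\qquad q=x_2-y_2,\qquad w=y_2/q,\qquad R(t)=x_2(P,t),\qquad \mathcal A(t)=\int_{S_1}y_2\,dq,
\]
with $S_1$ oriented from $O$ to $P$. By \eqref{signs}, $0\le w\le4\eps a$. The quantity $\mathcal A$ is half the area of the teardrop in $\{z_1=0\}$ bounded by $F_t(S_1)$ and its reflection, and $F(P,t)=(0,R(t))$ is the tip of the teardrop.

\begin{lemma}\label{geom}
\begin{enumerate}
\item[(a)] The functions $(p,q)$ are global coordinates on $\DD$. We have $q\ge R(t)$ on $S_2$, and $\{q\le R(t)\}$ is the rectangle $[0,1+a]\times[0,R(t)]$. On it, $w$ is nondecreasing in $p$.
\item[(b)] In these coordinates the heat operator is $\partial_t-g^{ij}\partial_i\partial_j$. It is uniformly parabolic, with $g^{11},g^{22}\le2$ and $g^{12}\le0$.
\item[(c)] We have $R'\le0$ and $\mathcal A'=-\theta(O,t)\le-\arctan a$. In particular, $T<\infty$, $\mathcal A\ge as/2$, and $R\ge500\sqrt s$.
\end{enumerate}
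\end{lemma}

\begin{proof}
(a) By \eqref{jac}, the Jacobian of $(p,q)$ is at least $\cos1$. The sides $S_1,S_3,S_4,S_5$ are thus mapped injectively into the lines $p=0$, $q=2N$, $p=1+a$, $q=0$.

On $S_2$, symmetry puts the unit tangent $Z$ in the span of $\partial_{y_1},\partial_{x_2}$ and the unit conormal $\nu$ in the span of $\partial_{x_1},\partial_{y_2}$. The Lagrangian condition gives $|Z(x_2)|=|\nu(x_1)|$, which is positive away from $P$. So $q=x_2$ increases strictly from $R(t)$ to $2N$ along $S_2$, and $0<p\le a$ on $S_2\setminus\{P\}$. Thus $\partial\DD$ is mapped homeomorphically to a Jordan curve. Counting the degree shows that $\DD$ is mapped bijectively onto the closed region it bounds. Finally, $dy_2\wedge dq=\frac12n_1d\mu$, so $\partial_py_2\ge0$.

(b) There are no first-order terms because $p$ and $q$ solve the heat equation. Ellipticity follows from $|\nabla p|^2,|\nabla q|^2\le2$ and the Jacobian bound. On the graph $y_i=u_{ij}x_j$ of a symmetric matrix,
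\[
\langle\nabla x_1,\nabla x_2\rangle=-\frac{u_{12}(u_{11}+u_{22})}{\det(1+u^2)}=-\tfrac12n_1\sin\theta.
\]
By density the outer identity holds on all Lagrangian planes. The rotation $z\mapsto(e^{-i\pi/4}z_1,e^{i\pi/4}z_2)$ preserves $n_1$ and $\theta$ and replaces $(x_1,x_2)$ by $(p,q)/\sqrt2$. Hence $g^{12}=-n_1\sin\theta\le0$.

(c) By symmetry and $y_2\ge0$, the unit tangent at $P$ pointing into $S_1$ is $\partial_{y_2}$. Since $\theta\ge0=\theta(P)$, we get $R'=\langle I\nabla\theta,\partial_{x_2}\rangle=-\langle\nabla\theta,\partial_{y_2}\rangle\le0$.

Next, $\mathcal A=\int_{S_1}(y_1dx_1+y_2dx_2)$, and this form vanishes at both endpoints. Cartan's formula and $\HH=I\nabla\theta$ give $\mathcal A'=\theta(P)-\theta(O)=-\theta(O)$. At $O$, the unit tangents of $S_5$ and $S_1$ are $(e^{i\psi_1},0)$ and $(0,e^{i\psi_2})$. By \eqref{signs}, $\arctan a\le\psi_1\le\pi/2$ and $0\le\psi_2\le\pi/4$. Thus $\theta(O)=\psi_1+\psi_2\ge\arctan a\ge a/2$. The last assertions follow from $0\le\mathcal A\le2\eps aR^2$.
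\end{proof}

\subsection*{Blow-up limits}

\begin{lemma}\label{blow}
Let $P_k\in\DD$, $t_k\uparrow T$, and $r_k=o(\sqrt{T-t_k})$. Suppose that $r_k|h|\le C$ on $\Sigma\times[0,t_k]$ and $r_k|h|(P_k,t_k)\ge c$. Then, along a subsequence, $|F(P_k,t_k)-F(P,t_k)|=O(r_k)$, and the surfaces $r_k^{-1}(F_{t_k}-F(P,t_k))$, based at $P_k$, converge to a complete surface on which $\theta\not\equiv0$.
\end{lemma}

\begin{proof}
Pass to a smooth pointed limit of the rescaled flows. It is a complete connected ancient flow with bounded curvature and, by Proposition~\ref{mono}, quadratic area growth. Its final slice $S$ is not flat. Distances below are intrinsic distances at time $t_k$, divided by $r_k$.

\smallskip\noindent\emph{Step 1. The location of $P_k$.}
If the distance from $P_k$ to $S_2$ tends to infinity, then $n_2\ge0$ on the limit flow. If the distance to the union of the other sides tends to infinity, then $n_1\ge0$ there. In either case one of the projections in \eqref{jac} has Jacobian at least $\cos1$. By completeness it is a covering, so the limit is an ancient entire graph with bounded gradient. Lemma~\ref{KS}(a), applied on large cylinders, shows that $\theta$ is constant. Then $S$ is a two-dimensional entire minimal graph with bounded gradient, hence a plane \cite{CO}. This is a contradiction.

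So, along a subsequence, $P_k$ stays at bounded distance from $S_2$ and from another side. This side is not $S_4$, on which $x_1=1$. It is not $S_5$, since $R(t_k)/r_k\to\infty$. As $R\le N$, we have $x_2\le3N/2$ on $S_1$, so exactly one of $S_1$ and $S_3$ stays at bounded distance.

In the case of $S_1$, the functions $z_1$ and $y_2$ are $O(r_k)$ at $P_k$. So is $q-R$, because $q\le R$ on $S_1$ and $q\ge R$ on $S_2$. We then center the rescaling at $F(P,t_k)$.

In the case of $S_3$, we center it at a nearest point of $S_3$, and we claim that $\theta\equiv0$ on $S$. For each $t_0\in(0,T)$, Hopf's lemma gives $K\ge1$ such that
\[
\theta\le Kx_1+4N^{-2}\bigl((2N-x_2)^2+2(t-t_0)\bigr)
\]
on $\DD$ at time $t_0$. The right side is a supersolution, is even across $S_3$, and dominates $\theta$ on the other sides. The inequality therefore persists, and $|\theta|\le8N^{-2}(T-t_0)$ on $S$. Letting $t_0\uparrow T$ proves the claim.

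\smallskip\noindent\emph{Step 2. Exclusion of holomorphic limits.}
It remains to show that $\theta\equiv0$ is impossible in both cases. If $\theta\equiv0$, then $S$ is a $J$-holomorphic curve, and it is properly immersed by the curvature and area bounds. An analytic curve in $\C^2$ with quadratic area growth is algebraic \cite{St}, and $S$ is a finite cover of the normalization of its image. Thus $S$ is a compact Riemann surface with finitely many punctures, on which the coordinates are meromorphic. Set
\[
(G_1,G_2)=\begin{cases}(y_1-iy_2,\ x_1+ix_2)&\text{in the case of }S_1,\\
(ix_1-x_2,\ iy_1+y_2)&\text{in the case of }S_3.\end{cases}
\]
By \eqref{signs} and reflection,
\begin{equation}\label{wedge}
|\re G_2|\le C|\re G_1|\qquad\text{on }S.
\end{equation}
So at each puncture $G_1$ has a pole of order at least that of $G_2$, and $dG_2/dG_1$ is finite there.

Suppose that $dG_1=0$ at a point of $S$, so that $dG_2\ne0$ there. Nearby, $n_1$ is a nonvanishing multiple of $\im(dG_1/dG_2)$, which changes sign by the open mapping theorem. The point is therefore a limit of points on copies of $S_1$ or $S_3$, respectively, and $\re G_1=0$ there. Now \eqref{wedge} forces $dG_2=0$, a contradiction.

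Hence $dG_2/dG_1$ is holomorphic on a compact Riemann surface. It is constant, so $S$ is flat, again a contradiction.
\end{proof}

\begin{corollary}\label{crit}
Let $\ell(t)=O(\sqrt s)$ be positive and nonincreasing. Suppose that $\theta(P_k,t_k)\to0$ whenever $P_k\in\DD$, $t_k\uparrow T$, and $|F(P_k,t_k)-F(P,t_k)|=o(\ell(t_k))$. Then $\ell|h|$ is bounded.
\end{corollary}

\begin{proof}
Otherwise choose $P_k\in\DD$ and $t_k\uparrow T$ at which $\ell|h|$ tends to infinity and is at least half its supremum over $\Sigma\times[0,t_k]$. Lemma~\ref{blow} applies with $r_k=|h|(P_k,t_k)^{-1}=o(\ell(t_k))$. The hypothesis gives $\theta\equiv0$ on the limit, a contradiction.
\end{proof}

\section{Sharpness of the lower bound}\label{s5}

We study the slope $w$ near $O$, using the coordinates $(p,q)$ and reflection across $S_1$ and $S_5$. For small $r>0$, set
\begin{gather*}
\mathcal P_r=\{p,q\le r,\ 0<s\le r^2\},\qquad \phi=\lim_{r\downarrow0}\sup_{\mathcal P_r}\theta\ge\arctan a,\\
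\ow(r)=\sup_{\mathcal P_r}w,\qquad \uw(r)=\inf\{w:q\le10r,\ s=r^2\}.
\end{gather*}
Then $\ow$ is nondecreasing, $\uw$ is continuous and positive, and $\uw\le\ow$.

\begin{lemma}\label{harn}
For $\Lambda\ge2$ and small $\Lambda r$,
\begin{align}
\uw(\Lambda r)&\le2\uw(r)\qquad\text{if }R(T-r^2)\ge10\Lambda r,\label{low}\\
\ow(r)&\le\sup\{w:p,q\le\Lambda r,\ s=4r^2\}+66\Lambda^{-2}\ow(\Lambda r).\label{up}
\end{align}
Moreover, $\ow(r)\le C\uw(r)$ for small $r$.
\end{lemma}

\begin{proof}
For \eqref{low}, put $t_0=T-\Lambda^2r^2$ and compare $y_2$ on $\{q\le10\Lambda r\}$, until time $T-r^2$, with
\[
\uw(\Lambda r)\,q\Bigl(1-\frac{q^2+12(t-t_0)}{100\Lambda^2r^2}\Bigr).
\]
For \eqref{up}, put $t_0=T-4r^2$, let $w_0$ be the supremum on its right side, and compare $y_2$ on $\{p,q\le\Lambda r\}$ with
\[
q\Bigl(w_0+\ow(\Lambda r)\frac{p^2+q^2+16(t-t_0)}{\Lambda^2r^2}\Bigr).
\]
By Lemma~\ref{geom}(b), these functions are a subsolution and a supersolution, respectively. The second region may meet $S_2$, but $y_2=0$ there.

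Take $\Lambda=20$. Since $R\ge500\sqrt s$, Lemma~\ref{KS}(c) and the monotonicity of $w$ in $p$ give $w_0\le C\uw(r)$. Hence
\[
\frac{\ow(r)}{\uw(r)}\le C+\frac13\,\frac{\ow(20r)}{\uw(20r)},
\]
and iteration bounds the ratio.
\end{proof}

\begin{lemma}\label{zero}
We have $\ow(r)\to0$ as $r\downarrow0$. As $t\uparrow T$, we have $R\to0$ and $R/\sqrt s\to\infty$.
\end{lemma}

\begin{proof}
Let $R_T=\lim_{t\uparrow T}R(t)$. If $\ow\not\to0$, Lemma~\ref{harn} gives $y_2\ge c\sqrt s$ on $\{q=\sqrt s\}$ near time $T$. For each $t_0$ near $T$, Hopf's lemma gives $K\ge1/c$ such that
\[
\theta\le Ks^{-1/2}y_2+4N^{-2}\bigl((q-R_T)^2+4(t-t_0)\bigr)\qquad\text{on }\{q\ge\sqrt s\}
\]
at time $t_0$. The right side is a supersolution and is even across $S_1$ and $S_4$. It dominates $\theta$ on $S_2$, $S_3$, and $\{q=\sqrt s\}$, so the inequality persists. Since $t_0$ is arbitrary, Corollary~\ref{crit} applies with $\ell=\sqrt s$. The singularity is then of Type~I, contrary to Theorem~\ref{main}.

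If $R_T>0$, then \eqref{low} with $\Lambda r$ fixed bounds $\uw$ away from zero, which is impossible. Finally, whenever $R\le\Lambda\sqrt s$ with $\Lambda\ge1$, we have $as/2\le\mathcal A\le\ow(\Lambda\sqrt s)\Lambda^2s/2$. For fixed $\Lambda$ this fails near $T$.
\end{proof}

Set
\[
m(t)=\ow(R(t)),\qquad \ell(t)=m(t)R(t),\qquad Z(t)=\frac{R(t)^2}{4s}.
\]
Both $m$ and $\ell$ are nonincreasing. We write $\sim$ when a ratio tends to one.

\begin{lemma}\label{profile}
For fixed $\Lambda>0$, we have $\ow(\Lambda r)\sim\ow(r)$ as $r\downarrow0$. For fixed $0<\kappa<1$, as $t\uparrow T$,
\begin{equation}\label{star}
w\sim m(t)\quad\text{and}\quad\theta\to\phi\qquad\text{uniformly on }\{p\le R(t),\ q\le\kappa R(t)\}.
\end{equation}
Consequently,
\begin{equation}\label{Z}
Z\sim\frac\phi{2m}\sim\frac{\phi^2s}{\ell^2}\longrightarrow\infty.
\end{equation}
\end{lemma}

\begin{proof}
By Lemmas~\ref{harn} and~\ref{zero}, $\limsup_{r\downarrow0}\ow(\Lambda r)/\ow(r)\le C_1$, with $C_1$ independent of $\Lambda$. Fix $\Lambda\ge2$ and consider
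\[
\mathcal K=\{p,q\le\Lambda r,\ \Lambda^{-2}r^2\le s\le\Lambda^2r^2\}.
\]
For $L\ge2\Lambda$ and small $r$, the backward cylinder of radius $Lr$ about $O$ ending at $s=\Lambda^{-2}r^2$ does not meet $S_2$. Lemma~\ref{KS}(b) gives $\operatorname{osc}_{\mathcal K}w\le C(\Lambda/L)^\gamma\ow(2Lr)$. Letting $r\downarrow0$ and then $L\to\infty$, we obtain $\operatorname{osc}_{\mathcal K}w=o(\ow(r))$. By \eqref{up},
\[
w(O,T-r^2)\le\ow(r)\le w(O,T-r^2)+\bigl(66C_1\Lambda^{-2}+o(1)\bigr)\ow(r).
\]
As $\Lambda$ is arbitrary, $w\sim\ow(r)$ uniformly on each $\mathcal K$. This implies the first assertion.

Similarly, Lemma~\ref{KS}(a) gives $\operatorname{osc}_{\mathcal K}\theta\to0$. Comparison with the supersolution $(p^2+q^2+8(4r^2-s))/(\Lambda r)^2$ gives $\sup_{\mathcal P_r}\theta\le\sup_{\mathcal K}\theta+34\Lambda^{-2}$. Hence $\theta\to\phi$ uniformly on each $\mathcal K$.

Now take $r=R(t)$, so that $s=o(r^2)$. The side $S_2$ does not enter $\{q<r\}$ up to time $t$. By Lemma~\ref{KS}, on the set in \eqref{star} the functions $w/\ow(r)$ and $\theta$ change by at most $C_\kappa\Lambda^{-\gamma}$ between the times $T-\Lambda^{-2}r^2$ and $t$. This proves \eqref{star}.

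Since $w\le m$ on $S_1$, \eqref{star} gives $\mathcal A\sim mR^2/2$. On the other hand, $\mathcal A\to0$ and $\mathcal A'\to-\phi$, so $\mathcal A\sim\phi s$. This yields \eqref{Z}.
\end{proof}

\begin{proposition}\label{tip}
We have $\max|h|\le C/\ell$ and $\max|\HH|\sim|\HH|(P,t)\sim\phi/\ell$. Every nonflat pointed limit of the time slices rescaled by $1/\ell$ is a translating soliton.
\end{proposition}

\begin{proof}
We first show that, as $t\uparrow T$,
\begin{equation}\label{sol}
\theta-\phi y_2/\ell(t)\longrightarrow0\qquad\text{uniformly on }\{p^2+(q-R(t))^2\le s\}.
\end{equation}
Fix a small $\sigma>0$. Given $t_1$ near $T$, put $R_1=R(t_1)$ and choose $t_0<t_1$ with $R(t_0)=(1+2\sigma)R_1$. Then $T-t_0=o(R_1^2)$. The function $u=\theta-\phi y_2/\ell(t_1)$ solves the heat equation, vanishes on $S_2$, and is even across $S_1$. Consider it on $\{p^2+(q-R_1)^2\le\sigma^2R_1^2\}$. By Lemma~\ref{profile}, $|u|\le C\sigma+o(1)$ there at time $t_0$. Also $|u|\le C$ there for $t_0\le t\le t_1$, since $y_2\le2R_1\ow(2R_1)$. The maximum principle gives
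\[
|u|\le C\sigma+o(1)+C\,\frac{p^2+(q-R_1)^2+8(t-t_0)}{\sigma^2R_1^2}.
\]
Letting $t_1\uparrow T$ and then $\sigma\downarrow0$ proves \eqref{sol}.

Since $\ell=o(\sqrt s)$, Corollary~\ref{crit} now gives $|h|\le C/\ell$. Consider a limit at scale $\ell$ with base points in $\DD$ mapped within $O(\ell)$ of $F(P,t)$. By \eqref{sol} and reflection, it satisfies $\theta=\phi y_2$. Hence
\[
\HH=\phi I(\partial_{y_2})^\top=-\phi\,(\partial_{x_2})^\perp.
\]
Such a limit is a translating soliton with $|\HH|\le\phi$. Equality holds at $P$, where $\partial_{y_2}$ is tangent. By Lemma~\ref{blow}, every nonflat limit is of this form up to the action of $\Gamma$. Applying this at the maximum points of $|\HH|$ gives $\ell\max|\HH|\to\phi$.
\end{proof}

\begin{proposition}\label{rate}
We have $Z\sim\log\tau$ as $t\uparrow T$.
\end{proposition}

\begin{proof}
Fix $0<\kappa<1$.

\smallskip\noindent\emph{Step 1. The lower bound.}
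By Proposition~\ref{tip} and Lemma~\ref{interior}, the intrinsic ball of radius $\ell$ about $P$ has $\int|\HH|^2d\mu\ge c$. Its image lies within distance $R+\ell\sim R$ of the origin. Thus \eqref{diss}, with $X=0$, and \eqref{Z} give
\[
\int^\infty\exp\Bigl(-\frac\phi{2\kappa m}\Bigr)d\tau<\infty.
\]
The integrand is nonincreasing, so it is eventually less than $1/\tau$. Hence $\liminf Z/\log\tau\ge\kappa$.

\smallskip\noindent\emph{Step 2. The upper bound.}
Let $t_1$ be near $T$, write $\tau_1=\tau(t_1)$, and suppose that $Z(t_1)>Z_0:=\kappa^{-4}\log\tau_1$. Choose $t_0<t_1$ with $Z(t_0)=Z_0$, and put $s_0=T-t_0$. Then $t_0\to T$ as $t_1\to T$. By \eqref{Z} and the monotonicity of $m$, we have $Z\ge\kappa^2Z_0$ on $[t_0,T)$. For $x\ge0$ and $t\ge t_0$, define
\[
E=\exp\Bigl(\frac{\kappa x^2}{4s}-\kappa^3Z_0\Bigr),\qquad
\psi(x,t)=x\Bigl(1-E-C_\kappa e^{-\kappa^3Z_0}\log\frac{s_0}s\Bigr).
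\]
This function is concave in $x$. With $C_\kappa=\frac32\exp\frac3{2(1-\kappa)}$, it satisfies
\[
\psi_t-\psi_{xx}=\frac xs\Bigl[\kappa E\Bigl(\frac32-(1-\kappa)\frac{x^2}{4s}\Bigr)-C_\kappa e^{-\kappa^3Z_0}\Bigr]\le0.
\]
Since $|\nabla x_2|\le1$, the function $\psi(x_2,t)$ is a subsolution on $\DD$. It vanishes on $S_5$ and is even across $S_1$ and $S_4$. It is nonpositive on $S_2\cup S_3$, where $x_2\ge R$ and hence $E\ge1$.

At time $t_0$ it is at most $x_2$, and is positive only where $x_2<\kappa R(t_0)$. There $y_2/x_2=w/(1+w)\ge\kappa m(t_0)$, by \eqref{star} and the monotonicity of $w$ in $p$. The maximum principle gives $y_2\ge\kappa m(t_0)\psi(x_2,t)$ for $t\ge t_0$. Divide by $x_2\ge q$ and approach $O$ at time $t_1$. We obtain
\[
m(t_1)\ge w(O,t_1)\ge\kappa m(t_0)\bigl(1-(1+C_\kappa\tau_1)\tau_1^{-1/\kappa}\bigr)=(\kappa-o(1))\,m(t_0).
\]
By \eqref{Z}, $Z(t_1)\le(\kappa^{-5}+o(1))\log\tau_1$. Letting $\kappa\uparrow1$ completes the proof.
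\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
The flow of Section~\ref{s4} solves \eqref{flow} for every $\beta$, with $\partial_tF=\HH$, $\alpha\le2a\le\delta$, and $T<\infty$. By Propositions~\ref{tip} and~\ref{rate} and by \eqref{Z},
\[
s\max|\HH|^2\sim\log\tau,\qquad s\max|h|^2\le C\log\tau.
\]
Since $\max|h|$ is comparable to $1/\ell$, the last assertion also follows from Proposition~\ref{tip}.
\end{proof}

\appendix
\section{Parabolic estimates}\label{app}

The first lemma is the usual interior estimate. It is obtained as in the proofs of \cite[Proposition 3.8 and Lemma 4.3]{WW}.

\begin{lemma}\label{interior}
Let $F$ be as in Theorem~\ref{main}, let $r$ be small, and let $r^2\le t_1<T$. Suppose that $|h|\le1/r$ in $B_r(F(\bar x,t_1))$ for $t\in[t_1-r^2,t_1]$. Then, in normal coordinates, the sheet through $(\bar x,t_1)$ is the graph of a function $u$ on a backward parabolic cylinder of radius $cr$, and $r^{j+2l-1}|D^j\partial_t^lu|\le C_{j,l}$ for all $j,l\ge0$.
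\end{lemma}

\begin{proof}
Rescale to $r=1$. During a time $c^2$, points move by $O(c^2)$ and the induced metric changes by a factor $1+O(c^2)$. Chords of length $c$ therefore turn by $O(c)$. By the curvature bound, the tangent planes near $\bar x$ stay within $O(c)$ of a fixed plane. This gives a graph of small slope with $D^2u$ and $\partial_tu$ bounded, so $Du$ is H\"older continuous. The graph solves a system $\partial_tu=A^{ij}(x,u,Du)\partial_i\partial_ju+B(x,u,Du)$ with smooth coefficients, which is uniformly parabolic because $v\ge c$ \cite[Section 3]{WW}. Interior Schauder estimates give the result.
\end{proof}

On a fixed cylinder in $\R^2\times\R$, Sobolev embedding and interpolation give
\begin{equation}\label{interp}
\|u\|_{C^2}\le C\|u\|_{H^4}\le C\|u\|_{L^2}^{1/2}\|u\|_{C^8}^{1/2}.
\end{equation}

Finally, we recall the interior estimate of Krylov and Safonov \cite{KS}, the boundary estimate of Krylov \cite{K}, and the boundary Harnack inequality \cite{G}.

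\begin{lemma}\label{KS}
Let $u(p,q,t)$ be a smooth solution of a uniformly parabolic equation $\partial_tu=g^{ij}\partial_i\partial_ju$. Set $\mathcal Q=(-1,1)^2\times(-1,0]$ and $\mathcal Q^+=\mathcal Q\cap\{q\ge0\}$.
\begin{enumerate}
\item[(a)] If $u$ is defined on $\mathcal Q$, its parabolic $C^\gamma$ norm on a compact subset is at most $C\sup|u|$.
\item[(b)] If $u$ is defined on $\mathcal Q^+$ and vanishes on $\{q=0\}$, the parabolic $C^\gamma$ norm of $u/q$ on a compact subset of $\mathcal Q^+$ is at most $C\sup|u|$.
\item[(c)] If moreover $u\ge0$ in (b), and $K_1,K_2\subset\mathcal Q^+$ are compact with $K_1$ strictly earlier than $K_2$, then $\sup_{K_1}u/q\le C\inf_{K_2}u/q$.
\end{enumerate}
Here $\gamma>0$ depends only on the ellipticity constants, and $C$ depends also on the compact sets.
\end{lemma}

\end{document}
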